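\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ow}{\overline{\omega}}
\newcommand{\Sf}{S_{\mathrm f}}
\newcommand{\Tmat}{\mathcal{T}_{\mathrm{mat}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
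\DeclareMathOperator{\poly}{poly}

\title{Solving SDP Below $mn^{2.5}$ Time:\\ A Long-Step IPM Framework and Sampled Implementation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives a randomized interior point method for semidefinite programming (SDP) with an $n\times n$ variable and $m$ linearly independent constraints. For $m\ge n^{3/4}$, with the current bounds for matrix multiplication, it reaches accuracy $\epsilon$ in time
\[
\big((mn)^{3/2}+mn^{9/4}\big)\cdot n^{o(1)}\cdot\log^{O(1)}(1/\epsilon).
\]

Under the same bounds, the solver of Huang, Jiang, Song, Tao and Zhang takes time $n^{9/2}$, that of Jiang, Kathuria, Lee, Padmanabhan and Song takes $mn^{5/2}+\sqrt n\,m^{9/4}$, and that of Song and Zhang takes $m^{3/2}n^2$ for $m\le n$. Our algorithm is polynomially faster than all three when $m=n^a$ with $5/8<a<2$. It matches the first at $m=\Theta(n^2)$.

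The main new tool is a centering step that reduces the divergence from the central path by a constant factor, however large that divergence is. The step comes from a low-accuracy solution of a convex program, which we find using small random samples of the constraint data.
\end{abstract}

\section{Introduction}

Semidefinite programs are linear optimization problems whose variable is a positive semidefinite (PSD) matrix. They underlie many approximation algorithms, including those for max-cut \cite{gw95} and sparsest cut \cite{arv09}. We study the cost of solving a general dense instance to high accuracy, that is, with polylogarithmic dependence on $1/\epsilon$.

\begin{definition}[Semidefinite programming]\label{def:sdp}
The input consists of $b\in\R^m$ and symmetric matrices $C,A_1,\dots,A_m\in\R^{n\times n}$, where the $A_i$ are linearly independent (so $m\le n^2$). The problem is
\[
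\max_{X\succeq0}\ \ip CX\quad\text{subject to}\quad \ip{A_i}X=b_i\quad\forall i\in[m].
\]
\end{definition}

Three interior point methods (IPMs) share the state of the art. Let $\omega$ be the exponent of matrix multiplication and $\alpha$ the dual exponent. The current bounds are $\omega\le9/4$ \cite{o26} and $\alpha\ge1/2$ \cite{u26,abz26}. The running times are\footnote{$\wt O(\cdot)$ suppresses factors $\log^{O(1)}(n/\epsilon)$, and $O^*(\cdot)$ also suppresses factors $n^{o(1)}$.}
\begin{itemize}
\item $O^*(n^\omega+m^{3/2}n^2)$ for $m\le n$, by Song and Zhang \cite{sz26};
\item $O^*(\sqrt n(mn^2+m^\omega+n^\omega))$, by Jiang, Kathuria, Lee, Padmanabhan and Song \cite{jklps20}, which is the best bound for $n\le m\le n^{16/9}$;
\item $O^*(\sqrt n(m^2+n^4)+m^\omega+n^{2\omega})$, by Huang, Jiang, Song, Tao and Zhang \cite{hjstz22}, which is the best bound for $m\ge n^{16/9}$.
\end{itemize}
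Each of these methods reads all $mn^2$ input entries in every iteration. For $m\ge n$ there are $\sqrt n$ iterations, so the cost would remain $mn^{2.5}$ even if all work on the Hessian were free. This leads to the following question.
\begin{center}
\emph{For $m\ge n$, can a dense SDP be solved faster than reading its input $\sqrt n$ times?}
\end{center}

\paragraph{Our results.} We show that it can, as soon as $m$ is polynomially smaller than $n^2$.

\begin{theorem}[Main result, informal version of Theorem~\ref{thm:main} and Corollary~\ref{cor:current}]\label{thm:informal}
For $m\ge n^{3/4}$, a randomized algorithm solves an SDP to accuracy $\epsilon$, with high probability, in time
\[
O^*\big((mn)^{3/2}+mn^{9/4}\big).
\]
For $n^{1/4}\le m\le n^{3/4}$, its running time is $O^*(m^{1/2}n^{21/8})$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
$m$ & $n^{3/4}$ & $n$ & $n^{3/2}$ & $n^{16/9}$ & $n^{1.9}$ & $\Theta(n^2)$\\ \hline
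\cite{hjstz22}, log barrier & 4.5 & 4.5 & 4.5 & 4.5 & 4.5 & 4.5\\ \hline
\cite{jklps20} & 3.25 & 3.5 & 4 & 4.5 & 4.775 & 5\\ \hline
\cite{sz26} & 3.125 & 3.5 & -- & -- & -- & --\\ \hline
Theorem~\ref{thm:informal} & \bf 3 & \bf 3.25 & \bf 3.75 & \bf 4.167 & \bf 4.35 & 4.5\\ \hline
\end{tabular}
\caption{Exponent of $n$ in the running time. Every row uses $\omega=9/4$ and $\alpha=1/2$.}
\end{table}

\begin{remark}
For all $m\ge n$ our bound is $O^*(m^{5/4}n^2)$. This is the cost of Gaussian elimination on the $m\times n^2$ constraint matrix using square block multiplication. The algorithm of \cite{hjstz22} meets this cost only for $m=\Theta(n^2)$.
\end{remark}

\begin{remark}
We obtain no improvement for $m\le n^{5/8}$. Nor do we for $m=\Theta(n^2)$, where $m^{9/4}$ is also the best known time for a dense linear system. Our accuracy guarantee and real-arithmetic model are those of \cite{jklps20,hjstz22}, but their algorithms are deterministic and ours is not.
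\end{remark}

\paragraph{Roadmap.} Section~\ref{sec:previous} recalls earlier methods, Section~\ref{sec:techniques} outlines ours, and Section~\ref{sec:related} credits the ideas we borrow. Section~\ref{sec:prelim} collects tools. Section~\ref{sec:alg} states the algorithm and the formal theorem, which is proved in Sections~\ref{sec:correct} and~\ref{sec:time}. The long step is analyzed in Section~\ref{sec:framework}, which needs only Sections~\ref{sec:prelim} and~\ref{sec:alg}. The appendices treat initialization and output.

\section{An Overview of Previous Techniques}\label{sec:previous}

The dual of Definition~\ref{def:sdp} minimizes $b^\top y$ subject to $S=\sum_iy_iA_i-C\succeq0$. The log barrier method \cite{nn94} tracks the slack $S_\eta$ of the minimizer of $\eta\, b^\top y-\log\det S$ as $\eta$ grows. If $\A\in\R^{m\times n^2}$ has the $A_i$ as rows, the Hessian of this function is $\A(S^{-1}\otimes S^{-1})\A^\top$.

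\paragraph{Central path.} Newton's method converges quickly only within constant local distance of $S_\eta$. This restricts the growth of $\eta$ to a factor $1+O(1/\sqrt n)$ per iteration. Computing the slack and the gradient then costs $mn^2$ each time. The robust analysis of \cite{hjstz22} tolerates errors in the gradient, but the solver there computes it exactly.

\paragraph{Amortization techniques.} The solver of \cite{jklps20} maintains a spectral approximation of $S$ by low-rank changes, and inverts the resulting Hessian in every iteration. The solver of \cite{hjstz22} uses the fact that a rank-$r$ change of $S$ changes the Hessian by rank $O(nr)$, and updates the inverse by the Woodbury identity. It multiplies by explicit Kronecker products, which leads to the terms $n^{4.5}$ and $n^{2\omega}$.

\section{Our Techniques}\label{sec:techniques}

There are two costs to remove. \textbf{Bottleneck 1} is the $\sqrt n$ passes over the data, which we address in Sections~\ref{sec:tech_long} and~\ref{sec:tech_sample}. \textbf{Bottleneck 2} is forming and inverting the Hessian, which we address in Section~\ref{sec:tech_hessian}.

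\subsection{Long steps from PSD corrections}\label{sec:tech_long}

Fix $D\in[1,n]$. We multiply $\eta$ by $1+\sqrt{D/n}$ in each round, so there are $\wt O(\sqrt{n/D})$ rounds. Following Permenter \cite{p20}, we keep one matrix $S\succ0$, not necessarily feasible, and measure its error by
\[
h(S,S_\eta)=\tr[S^{-1}S_\eta]+\tr[S_\eta^{-1}S]-2n.
\]
A round begins with $h=O(D)$ and must bring $h$ back to a small constant.

Rescale so that $S=I$. The Newton direction $\Delta_0$ makes $I+\Delta_0$ satisfy the dual equations and $(I-\Delta_0)/\eta$ the primal equations. Its spectral norm can be polynomial in $D$, and then only a short step along it is safe. We ask instead that
\[
I+\Delta+Z\qquad\text{and}\qquad (I-\Delta+W)/\eta
\]
satisfy these equations, where $\|\Delta\|_2=O(1)$ and $Z,W\succeq0$ absorb the large eigenvalues. We also ask that a complementarity measure $q(Z,W)$ be at most a small multiple of $h$.

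Three facts make this useful. Such corrections exist with $\tr[Z+W]=O(h)$. The function $q$ is convex. Finally, a step of constant length along $\Delta$ reduces $h$ by a constant factor. So $O(\log 2D)$ steps complete a round.

\subsection{Computing a step by sampling}\label{sec:tech_sample}

The pair $(Z,W)$ ranges over matrices of trace $O(D)$, so mirror-prox with matrix entropy finds it in $\wt O(D)$ iterations. Each iteration projects a matrix of Frobenius norm $O(D)$ onto the span of the rescaled constraints. An exact projection would cost $mn^2$.

The entropy geometry tolerates nearly unbiased noise of \emph{spectral} norm about $\sqrt D$, whatever its Frobenius norm. After a randomized Hadamard transform, $\wt O(m+nD)$ sampled coordinates of the constraint matrices give this accuracy. One step therefore costs
\[
O^*\big(mn^2+D\,(m^2+mnD+n^\omega)\big).
\]
For $m\ge n^{3/4}$ and $D=\min\{n^2/m,\sqrt n\}$, this is $O^*(mn^2)$. We thus cover the distance of $\sqrt D$ short steps for essentially the price of one.

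\subsection{Maintaining a sketched Hessian}\label{sec:tech_hessian}

The sampler needs only a constant-factor approximation of the inverse Hessian. We sketch the data down to $\wt O(m)$ coordinates and apply low-rank updates to the sketched Hessian. Later iterates depend on the sketch, so the sketch must work for every possible low-rank update. We redraw it when an update has rank above $m/n$. The updates between redraws then have only $\wt O(m)$ degrees of freedom, and a net argument applies.

\section{Related Work}\label{sec:related}

\paragraph{Other SDP solvers.} Cutting plane methods take time $O^*(m(mn^2+m^2+n^\omega))$ \cite{lsw15,jlsw20}. The result of \cite{sz26} comes from a barrier with parameter $\wt O(m)$, which saves iterations only when $m<n$. We follow the ordinary central path.

\paragraph{Geodesic methods.} The divergence $h$, the exponential update, the direction $\Delta_0$, and the use of primal-dual orthogonality to control $h$ are taken from \cite{p20}. Our addition is the corrections $Z,W$ and the convex program that determines them. Reaching high accuracy through rough solutions of a nonquadratic residual problem is familiar from $\ell_p$ regression \cite{akps19}. Our inner solver is the stochastic mirror-prox method of \cite{jnt11}.

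\paragraph{Sampling and sketching.} For linear programs, \cite{cls19,lsz19} use sampling and sketching to avoid a full matrix-vector product in each iteration. Our sampler uses the transform of \cite{ac09}. It refines its estimate with fresh samples, as do the golfing scheme \cite{g11} and the iterative Hessian sketch \cite{pw16}.

\paragraph{Lazy updates.} Resetting outlying eigenvalues is from \cite{jklps20}, and the Woodbury update of rank $O(nr)$ is from \cite{hjstz22}. Dyadic update schedules appear in \cite{lv21}, maintenance of sampled Hessians in \cite{ls15}, and nets of low-rank matrices in \cite{rfp10}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notations}

Let $\Sym$ be the space of symmetric $n\times n$ matrices with $\ip MN=\tr[MN]$. Orthogonal complements are taken in $\Sym$, and a matrix is identified with its vectorization when convenient. The spectral, Frobenius and Schatten-1 norms are $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_1$. We write $x_+=\max\{x,0\}$ and $\poly=(n/\epsilon)^{O(1)}$. ``With high probability'' means with probability at least $1-(\epsilon/n)^c$, for any fixed $c$ of our choice.

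Time counts arithmetic operations on real numbers. As in \cite{jklps20,hjstz22}, a spectral decomposition of an $n\times n$ symmetric matrix is treated as exact and charged $O^*(n^\omega)$.

\subsection{Tools: Divergence and distance}

For $U,V\succ0$, let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $U^{-1}V$, and define
\[
h(U,V):=\sum_i(\lambda_i+\lambda_i^{-1}-2),\qquad d(U,V):=\Big(\sum_i\log^2\lambda_i\Big)^{1/2}.
\]
Both are symmetric, and both are unchanged when the same congruence is applied to $U$ and $V$. The function $d$ is a metric \cite[Chapter 6]{b07}.

\begin{fact}\label{fac:h}
Let $V\succ0$, $h=h(I,V)$ and $M\in\Sym$. Put $|M|_h:=h\|M\|_2+\sqrt h\,\|M\|_F$. Then
\begin{enumerate}
\item $|\ip{V^{\pm1}-I}M|\le|M|_h$ and $\|V^{\pm1}-I\|_F\le h+\sqrt h$;
\item $\ip{V-I}{V^{-1}-I}=-h$, $\ \tr[I-V]\le\sqrt{nh}$, and $\|V^{\pm1}\|_2\le h+2$;
\item $\ip{V+V^{-1}}{M^2}\le h\|M\|_2^2+2\|M\|_F^2$.
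\end{enumerate}
\end{fact}
\begin{proof}
For an eigenvalue $\lambda$ of $V$, let $\nu=\lambda+\lambda^{-1}-2=(\lambda-1)^2/\lambda=-(\lambda-1)(\lambda^{-1}-1)$. These numbers are nonnegative, sum to $h$, and are unchanged by $\lambda\mapsto\lambda^{-1}$. If $\lambda\le1$, then $1-\lambda\le\sqrt\nu$. If $\lambda\ge1$, then $\lambda-1=\nu+(1-\lambda^{-1})\le\nu+\sqrt\nu$. Parts 1 and 2 follow by working in the eigenbasis of $V$ and using Cauchy--Schwarz. Part 3 holds because $V+V^{-1}-2I$ is PSD with trace $h$.
\end{proof}

\subsection{Tools: Random matrices}

The first fact is a consequence of the $2$-smoothness of the Schatten-$p$ norm with $p=2+\log n$.

\begin{fact}[\cite{bcl94,p75}]\label{fac:martingale}
If $\Xi_1,\dots,\Xi_k\in\Sym$ are martingale differences, then
\[
\E\Big\|\sum_i\Xi_i\Big\|_2^2\le O(\log 2n)\sum_i\E\|\Xi_i\|_2^2 .
\]
\end{fact}

Let $N$ be the least power of two with $N\ge n^2$, and embed $\R^{n\times n}$ in $\R^N$ by padding with zeros. A \emph{randomized Hadamard transform} is a matrix $\mathsf H\diag(\sigma)$, where $\mathsf H$ is the orthogonal Walsh--Hadamard matrix, with entries $\pm N^{-1/2}$, and $\sigma\in\{\pm1\}^N$ is uniform. It can be applied in time $O(N\log N)$.

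\begin{fact}[\cite{kw11}, with the restricted isometry bound of {\cite[Chapter 12]{fr13}}]\label{fac:jl}
There is a constant $c$ with the following property. Let $\mathcal N\subset\R^N$ be finite, let $0<p<1/2$, and let $k\ge c\log(2|\mathcal N|)\log^c(N/p)$. Let $\Phi$ consist of $k$ independent uniformly random rows of a randomized Hadamard transform, multiplied by $\sqrt{N/k}$. With probability at least $1-p$, every $x\in\mathcal N$ satisfies $0.99\|x\|_2\le\|\Phi x\|_2\le1.01\|x\|_2$.
\end{fact}

We call such a $\Phi$ a \emph{sketch}. It always satisfies $\|\Phi\|_2\le\|\Phi\|_F=\sqrt N\le2n$.

\subsection{Tools: Stochastic mirror-prox}

Let $\cK_\rho:=\{(M_1,M_2):M_1,M_2\succeq0,\ \tr[M_1+M_2]\le\rho\}$. With one slack coordinate added, this is a scaled spectahedron. We view tuples of matrices as block-diagonal matrices. The next statement is Corollary~1 of \cite{jnt11}, with the matrix entropy setup on each factor.

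\begin{theorem}[\cite{jnt11}]\label{thm:smp}
Let $\phi$ be convex-concave on $\cK_{5\rho}\times\cK_{6\rho}$, and let $\nabla\phi$ be $O(1)$-Lipschitz from $\|\cdot\|_1$ to $\|\cdot\|_2$. Suppose an oracle with fresh randomness returns, at any point, an estimate $g$ with $\|\E g-\nabla\phi\|_2\le\beta$ and $\E\|g-\nabla\phi\|_2^2\le v$. Then $k$ iterations of stochastic mirror-prox return $\bar z\in\cK_{5\rho}$ with
\[
\E\Big[\max_y\phi(\bar z,y)\Big]-\min_z\max_y\phi(z,y)\le O(\log2n)\cdot\Big(\frac{\rho^2}k+\rho\sqrt{\frac vk}+\rho\beta\Big).
\]
An iteration uses two oracle calls and $O(1)$ spectral decompositions and products of $n\times n$ matrices.
\end{theorem}

\subsection{Tools: Fast matrix multiplication}

Let $\Tmat(a,b,c)$ be the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix. Its exponent does not change when the three dimensions are permuted. Define
\[
\ow:=\max\{\omega,\ (5-\alpha)/2\}.
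\]
By \cite{o26} and \cite[Corollary 1.2]{u26}, we have $\ow\le9/4$.

\begin{fact}\label{fac:mm}
For $1\le k\le a$, we have $\Tmat(a,a,k)\le a^{o(1)}\big(a^2+a^{\ow-1/2}\sqrt k\big)$.
\end{fact}
\begin{proof}
The exponent of $\Tmat(a,a,a^x)$ is convex in $x$ \cite{lr83} and equals $2$ for $x\le\alpha$. It is at most $\ow-1/2+x/2$ at $x=\alpha$ and at $x=1$, hence also in between.
\end{proof}

\section{Our Algorithm and Result}\label{sec:alg}

\begin{theorem}[Main result]\label{thm:main}
Consider a feasible SDP as in Definition~\ref{def:sdp}, and a given $R>0$ such that every feasible $X$ has $\|X\|_2\le R$. Let $X^*$ be optimal. For every $0<\epsilon\le0.01$ and $D\in[1,n]$, with high probability Algorithm~\ref{alg:main} takes time
\begin{equation}\label{eq:time}
O^*\Big(\sqrt{n/D}\,\big(mn^2+m^2D+mnD^2+n^\omega D\big)+mn^{\ow}+m^{\ow-1/2}n\Big)
\end{equation}
and returns $X\succeq0$ with
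\begin{equation}\label{eq:accuracy}
\ip CX\ge\ip C{X^*}-\epsilon\|C\|_2R,\qquad
\sum_{i=1}^m|\ip{A_i}X-b_i|\le4n\epsilon\Big(R\sum_{i=1}^m\|A_i\|_1+\|b\|_1\Big).
\end{equation}
\end{theorem}
\begin{proof}
Combine Theorems~\ref{thm:correct} and~\ref{thm:time}.
\end{proof}

\begin{corollary}[Current exponents]\label{cor:current}
For $m\ge n^{1/4}$, the guarantee \eqref{eq:accuracy} can be reached in time $O^*((mn)^{3/2}+mn^{9/4}+m^{1/2}n^{21/8})$. The last term is dominated by the second when $m\ge n^{3/4}$.
\end{corollary}
\begin{proof}
Use $\omega\le\ow\le9/4$ and take $D=\min\{n^2/m,\ n^{1/2},\ m/n^{1/4}\}\ge1$. Each of $m^2D$, $mnD^2$ and $n^\omega D$ is then at most $mn^2$. So the first term of \eqref{eq:time} is $O(mn^{5/2}/\sqrt D)$, and the three possible values of $D$ give the three stated terms. Finally, $m^{7/4}n\le(mn)^{3/2}$ because $m\le n^2$.
\end{proof}

\begin{remark}
The improvement does not depend on the 2026 bounds for matrix multiplication. With the older values $\omega<2.373$ and $\alpha>0.31$, Theorem~\ref{thm:main} gives $O^*((mn)^{3/2}+mn^{2.373}+m^{1.873}n)$ for $m\ge n$. For $m=n^a$ with $1\le a<2$, this is polynomially below the bounds of \cite{jklps20,hjstz22} at those values.
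\end{remark}

\paragraph{Normal form.} We first apply the standard transformation of Appendix~\ref{app:init}. It increases $n$ by two and $m$ by one, and fixes an accuracy $\epsilon_0=1/\poly$. Outside that appendix, the remaining definitions and proofs refer to the transformed instance. There $X=I$ is primal feasible, and we know a dual slack $\Sf$ with $\|\Sf-I\|_F\le1/20$.

Let $\cL=\mathrm{span}\{A_i\}$. Both programs are strictly feasible, so the central path exists. Its point $S_\eta$ is the unique positive definite matrix with
\begin{equation}\label{eq:path}
S_\eta\in\Sf+\cL,\qquad S_\eta^{-1}\in\eta I+\cL^\perp .
\end{equation}

\begin{definition}[Scaling and preconditioner]\label{def:scaling}
Let $\delta=10^{-3}$. An invertible matrix $\Gamma$ is a \emph{scaling} for $S\succ0$ if $\wh S:=\Gamma S\Gamma^\top$ satisfies $e^{-\delta}I\preceq\wh S\preceq e^\delta I$.

Let $\A_\Gamma\in\R^{m\times n^2}$ have rows $\Gamma A_i\Gamma^\top$, and let $\cL_\Gamma$ be their span. Let $P$ and $Q$ be the orthogonal projections of $\Sym$ onto $\cL_\Gamma$ and $\cL_\Gamma^\perp$. A symmetric matrix $G$ is a \emph{preconditioner} for $\Gamma$ if
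\[
\tfrac12(\A_\Gamma\A_\Gamma^\top)^{-1}\preceq G\preceq(\A_\Gamma\A_\Gamma^\top)^{-1}.
\]
\end{definition}

\begin{definition}[Step problem]\label{def:step}
Given $S\succ0$, a scaling $\Gamma$ for $S$, and $\eta,\rho>0$, define
\begin{align*}
\Delta_0&:=Q(\Gamma\Sf\Gamma^\top-\wh S)-P(\eta\,\Gamma^{-\top}\Gamma^{-1}-\wh S^{-1}),\\
\Delta=\Delta(Z,W)&:=\Delta_0-QZ+PW,\\
q(Z,W)&:=\ip Z{2I-\Delta}+\ip W{2I+\Delta}+\ip ZW,\\
\Psi(Z,W)&:=q(Z,W)+6\rho\,(\|\Delta\|_2-2)_+ .
\end{align*}
A matrix $\wt\Delta\in\Sym$ is a \emph{good direction} if $\|\wt\Delta-\Delta(Z,W)\|_F\le10^{-6}/n$ for some $(Z,W)\in\cK_{5\rho}$ with $\Psi(Z,W)\le\rho/10$.
\end{definition}

\begin{algorithm}[ht]
\caption{The long-step SDP solver, with parameter $D$.}\label{alg:main}
\begin{algorithmic}[1]
\State $t\gets0$, $\ \eta\gets1$, $\ S^{(0)}\gets I$, $\ \textsc{Maintain}(0)$
\While{$\eta<2n/\epsilon_0^2$} \Comment{One round}
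  \State $\eta\gets(1+\sqrt{D/n})\,\eta$, $\ \rho\gets2D$
  \While{$\rho>0.01$} \Comment{One step}
    \State Compute a good direction $\wt\Delta$ for $(S^{(t)},\Gamma_t,\eta,\rho)$ \Comment{Lemma~\ref{lem:solve}}
    \State $\wh S\gets\Gamma_tS^{(t)}\Gamma_t^\top$, $\ S^{(t+1)}\gets\Gamma_t^{-1}\wh S^{1/2}\exp(\wt\Delta/20)\,\wh S^{1/2}\Gamma_t^{-\top}$
    \State $t\gets t+1$, $\ \rho\gets0.98\rho$, $\ \textsc{Maintain}(t)$ \Comment{Algorithm~\ref{alg:maintain}}
  \EndWhile
\EndWhile
\State \Return the primal solution given by Lemmas~\ref{lem:primal} and~\ref{lem:init}
\end{algorithmic}
\end{algorithm}

The total number $T$ of steps is known in advance, and $T=O(\sqrt{n/D}\,\log(n/\epsilon)\log2D)$. Put $\ell=\lceil\log_2(T+1)\rceil$ and $\gamma=\delta/\ell$. Let $w(t)\le\ell$ be the number of ones in the binary expansion of $t$. The \emph{parent} $p(t)$ of $t\ge1$ is obtained by clearing the lowest of these ones, so $w(p(t))=w(t)-1$.

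\begin{algorithm}[ht]
\caption{$\textsc{Maintain}(t)$, which computes $\Gamma_t$, $\A_{\Gamma_t}$ and $G_t$.}\label{alg:maintain}
\begin{algorithmic}[1]
\If{$t=0$}
  \State $\Gamma_0\gets I$
\Else
  \State $p\gets p(t)$, and compute the spectral decomposition $\Gamma_pS^{(t)}\Gamma_p^\top=\sum_i\lambda_iu_iu_i^\top$
  \State $\mathcal I\gets\{i:|\log\lambda_i|>w(t)\gamma\}$, $\ r_t\gets|\mathcal I|$
  \State $J_t\gets I+\sum_{i\in\mathcal I}(\lambda_i^{-1/2}-1)u_iu_i^\top$, $\ \Gamma_t\gets J_t\Gamma_p$
  \State Compute $\A_{\Gamma_t}$ from $\A_{\Gamma_p}$
\EndIf
\If{$t=0$ or $nr_t>m$}
  \State Draw a new sketch $\Phi_t$ with $\wt O(m)$ rows \Comment{Size fixed in Lemma~\ref{lem:precond}}
\Else
  \State $\Phi_t\gets\Phi_p$
\EndIf
\State $\B_t\gets\Phi_t\A_{\Gamma_t}^\top$, $\ G_t\gets\frac34(\B_t^\top\B_t)^{-1}$ \Comment{Computed as in Lemma~\ref{lem:cost}}
\end{algorithmic}
\end{algorithm}

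\section{Correctness}\label{sec:correct}

\begin{theorem}[Correctness of Algorithm~\ref{alg:main}]\label{thm:correct}
With high probability, the output satisfies \eqref{eq:accuracy}, and $d(S^{(t)},S^{(t+1)})\le\sqrt{2D}$ for all $t<T$.
\end{theorem}
\begin{proof}
We show by induction that $h(S^{(t)},S_\eta)\le0.01$ whenever the outer loop condition is tested, and $h(S^{(t)},S_\eta)\le\rho$ whenever the inner one is tested. Part 1 of Lemma~\ref{lem:eta} gives the initial case. Part 3 gives the bound $2D$ at the start of each round.

Suppose the invariant has held so far. By Lemma~\ref{lem:eta}, each of $h(I,S_1)$, $h(S_1,S_\eta)$ and $h(S_\eta,S^{(t)})$ is at most $\poly$. Fact~\ref{fac:h} then gives $\|(S^{(t)})^{\pm1}\|_2\le\poly$. By Lemma~\ref{lem:scaling}, $\Gamma_t$ is a scaling for $S^{(t)}$. Hence, at this and all earlier times,
\begin{equation}\label{eq:kappa}
\|\Gamma_t\|_2,\ \|\Gamma_t^{-1}\|_2\le\kappa
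\end{equation}
for a number $\kappa=\poly$ fixed in advance.

Lemma~\ref{lem:precond} now shows that $G_t$ is a preconditioner, so Lemma~\ref{lem:solve} finds a good direction. Lemma~\ref{lem:move} gives $h(S^{(t+1)},S_\eta)\le0.98\rho$ and $d(S^{(t)},S^{(t+1)})\le\sqrt{2D}$. A union bound over the $T$ steps completes the induction. At termination, Lemmas~\ref{lem:primal} and~\ref{lem:init} give \eqref{eq:accuracy}.
\end{proof}

\subsection{Scaling and preconditioner maintenance}

\begin{lemma}[Scaling]\label{lem:scaling}
All eigenvalues of $\Gamma_tS^{(t)}\Gamma_t^\top$ lie in $[e^{-w(t)\gamma},e^{w(t)\gamma}]$. In particular, $\Gamma_t$ is a scaling for $S^{(t)}$.
\end{lemma}
\begin{proof}
For $t=0$ the matrix is $I$. For $t\ge1$, congruence by $J_t$ replaces each $\lambda_i$ outside this interval by $1$ and keeps the others. Also $w(t)\gamma\le\delta$.
\end{proof}

\begin{lemma}[Preconditioner]\label{lem:precond}
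Sketches with $\wt O(m)$ rows suffice for the following to hold with high probability. For every $t$ such that \eqref{eq:kappa} holds up to time $t$, the matrix $G_t$ is a preconditioner for $\Gamma_t$. The iterates may depend on the sketches drawn earlier.
\end{lemma}
\begin{proof}
Let $a$ be a time at which a new sketch $\Phi$ is drawn, and condition on everything before the draw. Let $k=\lfloor\ell m/n\rfloor$ and
\[
\mathcal U:=\{M=JM'J^\top:\ M'\in\cL_{\Gamma_a},\ \rank(J-I)\le k,\ \|J^{-1}\|_2\le\kappa^2,\ \|M\|_F=1\}.
\]
This set does not depend on $\Phi$.

For $M\in\mathcal U$ we have $\|M'\|_F\le\kappa^4$. The difference $M-M'=(J-I)M'J^\top+M'(J-I)^\top$ has rank at most $2k$ and Frobenius norm at most $2\kappa^4$. So $M=M'+U_1U_2^\top$, where $U_1,U_2\in\R^{n\times2k}$ have entries bounded by $2\kappa^4$. Using an orthonormal basis of $\cL_{\Gamma_a}$ for $M'$, this describes $M$ by $m+4nk=\wt O(m)$ parameters of size at most $\poly$. Round them to a grid of width $1/\poly$. We obtain a set $\mathcal N$ of size $\exp(\wt O(m))$ that has a point within $1/(200n)$ of each $M\in\mathcal U$.

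Apply Fact~\ref{fac:jl} to $\mathcal N$. This requires $\wt O(m)$ rows. Since $\|\Phi\|_2\le2n$, with high probability $0.96\le\|\Phi M\|_2\le1.04$ for all $M\in\mathcal U$.

Now suppose time $t$ inherits $\Phi$ from $a$. Then $J=\Gamma_t\Gamma_a^{-1}$ is a product of at most $\ell$ factors $J_{t'}$, each with $r_{t'}\le m/n$. So $\rank(J-I)\le k$, and $\|J^{-1}\|_2\le\kappa^2$ by \eqref{eq:kappa}. The unit sphere of $\cL_{\Gamma_t}$ therefore lies in $\mathcal U$. This gives
\[
\tfrac34\A_{\Gamma_t}\A_{\Gamma_t}^\top\preceq\B_t^\top\B_t\preceq\tfrac54\A_{\Gamma_t}\A_{\Gamma_t}^\top .
\]
Invert these inequalities and take a union bound over $a$.
\end{proof}

\subsection{Sampling the projection}

\begin{lemma}[Projection]\label{lem:proj}
Suppose $\A_\Gamma$ and a preconditioner $G$ are given, and let $\xi=1/\poly$.
\begin{enumerate}
\item For any $M\in\Sym$, one can compute $PM$ to Frobenius error $\xi\|M\|_F$ in time $\wt O(mn^2)$.
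\item There is a preprocessing step of cost $\wt O(mn^2)$ after which, with high probability, the following holds for all $M\in\Sym$ simultaneously. Using fresh randomness and time $\wt O(m^2+mnD+n^2)$, one can compute $\wh P(M)\in\Sym$ with
\[
\|\E\wh P(M)-PM\|_F\le\xi\|M\|_F,\qquad \E\|\wh P(M)-PM\|_2^2\le\wt O(1/D)\cdot\|M\|_F^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\wt P=\A_\Gamma^\top G\A_\Gamma$, viewed as an operator on $\Sym$. Its range is $\cL_\Gamma$, and $\frac12P\preceq\wt P\preceq P$. Let $k=\lceil\log_2(n/\xi)\rceil$. The iteration $Y\gets Y+\wt P(M-Y)$, started at $0$, at least halves $\|Y-PM\|_F$ each time. An iteration costs $O(mn^2)$, so $k$ iterations prove Part 1. For Part 2 we run a sampled version of this iteration.

\paragraph{Step 1: preprocessing.} Draw a new randomized Hadamard transform. For $j\in[N]$, arrange the first $n^2$ entries of its $j$-th row as an $n\times n$ matrix, and let $O_j$ be the symmetric part of that matrix. By orthogonality, every $M\in\Sym$ satisfies
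\begin{equation}\label{eq:frame}
\sum_j\ip{O_j}MO_j=M,\qquad\sum_j\ip{O_j}M^2=\|M\|_F^2 .
\end{equation}
Compute the vectors $f_j=\A_\Gamma O_j\in\R^m$ for all $j$. This takes $m$ fast transforms, or time $\wt O(mn^2)$.

Consider the family of operators consisting of the identity and $(P-\wt P)^i\wt P$ for $0\le i<k$. Each is a contraction in Frobenius norm and is independent of the new signs. We claim that, with high probability and for some $\Lambda=O(\log(n/\epsilon))$,
\begin{equation}\label{eq:incoherent}
\|\cM O_j\|_2^2\le\Lambda n/N\quad\text{and}\quad\|\wt PO_j\|_F^2\le\Lambda m/N
\end{equation}
for all $j$ and all $\cM$ in the family.

For fixed $F\in\Sym$ with $\|F\|_F\le1$, Hoeffding's inequality gives $\Pr[|\ip F{O_j}|>x]\le2e^{-Nx^2/2}$. For the first bound, take $F=\cM^*(uu^\top)$, with $u$ in a $1/4$-net of the unit sphere of $\R^n$ of size at most $9^n$. For the second, take $F=\wt PF'$, with $F'$ in a $1/2$-net of the unit sphere of $\cL_\Gamma$ of size at most $5^m$. In each case the norm in \eqref{eq:incoherent} is at most twice the maximum of $|\ip F{O_j}|$ over the net. A union bound proves the claim. Fix signs for which \eqref{eq:incoherent} holds. This event does not involve $M$.

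\paragraph{Step 2: one sample.} Let $s=\lceil4\Lambda m+nD\rceil$. Draw $j_1,\dots,j_s\in[N]$ independently and uniformly, and define
\[
\Pi M:=\frac Ns\sum_{a=1}^s\ip{O_{j_a}}MO_{j_a}.
\]
By \eqref{eq:frame}, $\E\,\Pi M=M$ and $\E\ip{O_{j_a}}M^2=\|M\|_F^2/N$. Independence and \eqref{eq:incoherent} give
\begin{equation}\label{eq:varF}
\E\|\wt P(\Pi M-M)\|_F^2\le s\cdot\frac{N^2}{s^2}\cdot\frac{\|M\|_F^2}N\cdot\frac{\Lambda m}N\le\frac14\|M\|_F^2 .
\end{equation}
Centering a random matrix multiplies the second moment of its norm by at most $4$. So for each $\cM$ in the family, Fact~\ref{fac:martingale} gives
\begin{equation}\label{eq:var2}
\E\|\cM(\Pi M-M)\|_2^2\le O(\log2n)\cdot s\cdot\frac{N^2}{s^2}\cdot\frac{\|M\|_F^2}N\cdot\frac{\Lambda n}N\le\wt O(1/D)\|M\|_F^2 .
\end{equation}

\paragraph{Step 3: the estimator.} With independent copies $\Pi_0,\dots,\Pi_k$ of $\Pi$, set
\[
Y_0=0,\qquad Y_{i+1}=Y_i+\wt P\,\Pi_i(M-Y_i)\quad(0\le i<k),\qquad\wh P(M)=\Pi_kY_k .
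\]
The error $e_i=Y_i-PM$ lies in $\cL_\Gamma$ and obeys
\[
e_{i+1}=(P-\wt P)e_i+\wt P(\Pi_i-\mathrm{Id})(M-Y_i).
\]
The last term has conditional mean zero, and $\|M-Y_i\|_F^2=\|QM\|_F^2+\|e_i\|_F^2$. By \eqref{eq:varF},
\[
\E\|e_{i+1}\|_F^2\le\tfrac14\E\|e_i\|_F^2+\tfrac14\big(\|M\|_F^2+\E\|e_i\|_F^2\big).
\]
By induction $\E\|e_i\|_F^2\le\|M\|_F^2$. Hence $\E\|M-Y_i\|_F^2\le2\|M\|_F^2$ and $\E\|Y_k\|_F^2\le4\|M\|_F^2$. Unrolling the recurrence gives
\[
\wh P(M)-PM=-(P-\wt P)^kM+\sum_{i<k}(P-\wt P)^{k-1-i}\wt P(\Pi_i-\mathrm{Id})(M-Y_i)+(\Pi_k-\mathrm{Id})Y_k .
\]
The first term is the bias. Its Frobenius norm is at most $2^{-k}\|M\|_F\le(\xi/n)\|M\|_F$. The other $k+1$ terms are martingale differences. Apply \eqref{eq:var2} to each of them, conditionally on the past, and then apply Fact~\ref{fac:martingale}. This gives the second moment bound.

\paragraph{Step 4: cost.} One fast transform gives all the numbers $\ip{O_j}M$. We store $Y_i$ as the vector $y_i\in\R^m$ with $Y_i=\A_\Gamma^\top y_i$. The update is
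\[
y_{i+1}=y_i+\frac Ns\,G\sum_{a=1}^s\big(\ip{O_{j_a}}M-f_{j_a}^\top y_i\big)f_{j_a},
\]
which costs $O(ms+m^2)$. To form $\Pi_kY_k$, compute the $s$ numbers $f_{j_a}^\top y_k$, apply one inverse transform, and symmetrize. The total is $\wt O(ms+n^2)$.
\end{proof}

\subsection{Solving the step problem}

\begin{lemma}[Finding a good direction]\label{lem:solve}
Let $h(S,S_\eta)\le\rho$, where $0.01\le\rho\le2D$ and $\eta\le\poly$. Suppose we are given a scaling $\Gamma$ for $S$ satisfying \eqref{eq:kappa}, the matrix $\A_\Gamma$, and a preconditioner. Then a good direction can be found with high probability in time
\[
O^*(mn^2+m^2D+mnD^2+n^\omega D).
\]
\end{lemma}
\begin{proof}
Substitute $\Delta=\Delta_0-QZ+PW$ into $q$. The cross terms cancel, because $\ip{QZ}W+\ip Z{PW}=\ip ZW$. What remains is the convex function
\[
q(Z,W)=2\tr[Z+W]+\ip{\Delta_0}{W-Z}+\|QZ\|_F^2+\|PW\|_F^2 .
\]
For $(Y_1,Y_2)\in\cK_{6\rho}$ and $Y=Y_1-Y_2$, let
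\[
\phi(Z,W;Y_1,Y_2):=q(Z,W)+\ip Y{\Delta(Z,W)}-2\tr[Y_1+Y_2].
\]
This function is convex-concave, and its maximum over $\cK_{6\rho}$ is $\Psi(Z,W)$. By Lemma~\ref{lem:exist}, $\min_{\cK_{5\rho}}\Psi\le0$. The gradient of $\phi$ is
\begin{align*}
\nabla_Z\phi&=2I-\Delta_0+Q(2Z-Y), & \nabla_{Y_1}\phi&=\Delta-2I,\\
\nabla_W\phi&=2I+\Delta_0+P(2W+Y), & \nabla_{Y_2}\phi&=-\Delta-2I,
\end{align*}
where $\Delta=\Delta_0-Z+P(Z+W)$. It is $O(1)$-Lipschitz from $\|\cdot\|_1$ to $\|\cdot\|_2$, since $\|PM\|_2$ and $\|QM\|_2$ are at most $\|M\|_F\le\|M\|_1$.

The two matrices projected in the definition of $\Delta_0$ have norm at most $\poly$. So Part 1 of Lemma~\ref{lem:proj} computes $\Delta_0$ once, to any error $1/\poly$. Since $Q=\mathrm{Id}-P$, a gradient then needs three applications of $P$ to matrices of Frobenius norm $O(\rho)$. Replace these by $\wh P$. This gives an oracle for Theorem~\ref{thm:smp} with $v=\wt O(\rho^2/D)=\wt O(D)$ and with bias $\beta=1/\poly$ as small as we like. A suitable number $\wt O(D)$ of iterations makes the expected suboptimality at most $\rho/40$.

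By Markov's inequality, one run returns a point with $\Psi\le\rho/20$ with probability at least $1/2$. Make $O(\log(n/\epsilon))$ independent runs. Evaluate $\Psi$ at each result to error $\rho/40$, using Part 1 of Lemma~\ref{lem:proj}, and keep the best. With high probability this point has $\Psi\le\rho/10$. One more use of Part 1 gives $\wt\Delta$.

The total cost is $\wt O(mn^2)+\wt O(D)\cdot O^*(m^2+mnD+n^\omega)$.
\end{proof}

\section{Time Analysis}\label{sec:time}

Throughout this section we assume the high-probability events used in Theorem~\ref{thm:correct}.

\begin{theorem}[Running time of Algorithm~\ref{alg:main}]\label{thm:time}
The running time of Algorithm~\ref{alg:main} is bounded by \eqref{eq:time}.
\end{theorem}
\begin{proof}
There are $T=\wt O(\sqrt{n/D})$ steps. By Lemma~\ref{lem:solve}, finding the directions and updating $S$ costs the first term of \eqref{eq:time}. By Lemmas~\ref{lem:cost} and~\ref{lem:amortize}, all calls to \textsc{Maintain} together cost
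\[
O^*\Big(m^\omega+T(mn^2+n^\omega)+\sqrt n\,\big(mn^{\ow-1/2}+m^{\ow-1/2}\sqrt n\big)\Big).
\]
Here $m^\omega\le m^{\ow-1/2}n$ because $m\le n^2$. The work in the appendices takes time $O^*(mn^2+n^\omega)$.
\end{proof}

\subsection{Cost per update}

\begin{lemma}[Cost of \textsc{Maintain}]\label{lem:cost}
$\textsc{Maintain}(0)$ takes time $O^*(mn^2+m^\omega)$. For $t\ge1$, $\textsc{Maintain}(t)$ takes time
\[
O^*\Big(mn^2+n^\omega+\sqrt{r_t}\,\big(mn^{\ow-1/2}+m^{\ow-1/2}\sqrt n\big)\Big).
\]
\end{lemma}
\begin{proof}
Given $\A_{\Gamma_t}$, the matrix $\B_t$ costs $m$ fast transforms. Computing $G_t$ directly from $\B_t$ costs $O^*(m^\omega)$. This covers $t=0$.

For $t\ge1$, write $p=p(t)$, $r=r_t$ and $J_t=I+U\Sigma U^\top$, with $U\in\R^{n\times r}$ and $\Sigma$ diagonal. Finding $J_t$ and $\Gamma_t$ costs $O^*(n^\omega)$. For $M\in\Sym$,
\begin{equation}\label{eq:lowrank}
J_tMJ_t-M=\mathcal F(MU),\qquad\text{where}\quad\mathcal F(Y):=U\Sigma Y^\top J_t+Y\Sigma U^\top .
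\end{equation}
So each row of $\A_{\Gamma_t}$ is obtained from that of $\A_{\Gamma_p}$ in time $O^*(n^2+\Tmat(n,n,r))$. By Fact~\ref{fac:mm}, all $m$ rows cost $O^*(mn^2+mn^{\ow-1/2}\sqrt r)$.

If $nr>m$, we compute $G_t$ directly, and $m^\omega\le m^{\ow-1/2}\sqrt{nr}$.

If $nr\le m$, then $\Phi_t=\Phi_p$, and \eqref{eq:lowrank} gives $\B_t-\B_p=\B'\B''$. Here $\B''\in\R^{nr\times m}$ has the already computed columns $\Gamma_pA_i\Gamma_p^\top U$. The matrix $\B'$ has the $nr$ columns $\Phi_p\mathcal F(Y)$, where $Y$ ranges over the standard basis of $\R^{n\times r}$. Each such $\mathcal F(Y)$ is a sum of two known outer products, so $\B'$ costs $\wt O(nr\cdot n^2)\le\wt O(mn^2)$. Then
\[
\B_t^\top\B_t-\B_p^\top\B_p=(\B_t^\top\B')\,\B''+\B''^\top(\B'^\top\B_p)
\]
is an explicit factorization of rank at most $2nr$. Both Gram matrices are invertible by Lemma~\ref{lem:precond}. The Woodbury identity therefore gives $G_t$ from $G_p$ in time $O^*(m^2+\Tmat(m,m,nr))$. By Fact~\ref{fac:mm} this is $O^*(m^2+m^{\ow-1/2}\sqrt{nr})$, and $m^2\le mn^2$.
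\end{proof}

\subsection{Amortized analysis}

\begin{lemma}[Ranks of the updates]\label{lem:amortize}
We have $\sum_{t=1}^T\sqrt{r_t}=\wt O(\sqrt n)$.
\end{lemma}
\begin{proof}
Let $p=p(t)$, $M=\Gamma_pS^{(t)}\Gamma_p^\top$ and $M'=\Gamma_pS^{(p)}\Gamma_p^\top$. By Lemma~\ref{lem:scaling}, the quotients $u^\top Mu/u^\top u$ and $u^\top Mu/u^\top M'u$ agree up to a factor $e^{\pm(w(t)-1)\gamma}$. By the Courant--Fischer theorem, so do the ordered eigenvalues of $M$ and of $M'^{-1}M$.

Thus $M'^{-1}M$ has at least $r_t$ eigenvalues $\lambda$ with $|\log\lambda|>\gamma$. Theorem~\ref{thm:correct} and the triangle inequality give
\[
\gamma\sqrt{r_t}\le d(M',M)=d(S^{(p)},S^{(t)})\le(t-p)\sqrt{2D}.
\]
For each $j<\ell$, at most $T/2^j$ indices $t$ have $t-p(t)=2^j$. So $\sum_t(t-p(t))\le T\ell$, and
\[
\sum_t\sqrt{r_t}\le T\ell\sqrt{2D}/\gamma=\wt O(\sqrt n).\qedhere
\]
\end{proof}

\section{The Long-Step Interior Point Framework for SDP}\label{sec:framework}

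This section is deterministic. We first prove an inequality that holds for every pair of corrections. It implies both that the step problem has a solution of small trace and that any good direction makes progress.

\subsection{Definitions and the basic inequality}

Fix $S$, $\Gamma$ and $\eta$ as in Definition~\ref{def:step}, and put $h=h(S,S_\eta)$. Define
\[
\wh S_\eta=\Gamma S_\eta\Gamma^\top,\qquad E_s=\wh S_\eta-\wh S,\qquad E_x=\wh S_\eta^{-1}-\wh S^{-1},\qquad V=\wh S^{-1/2}\wh S_\eta\wh S^{-1/2}.
\]
Then $h=h(I,V)$ and $E_s,E_x\succeq-1.1I$. By \eqref{eq:path},
\begin{equation}\label{eq:known}
QE_s=Q(\Gamma\Sf\Gamma^\top-\wh S),\qquad PE_x=P(\eta\,\Gamma^{-\top}\Gamma^{-1}-\wh S^{-1}).
\end{equation}
So $\Delta_0=QE_s-PE_x$, and $\Delta=\Delta(Z,W)$ is the unique matrix with
\begin{equation}\label{eq:membership}
\Delta+Z-E_s\in\cL_\Gamma,\qquad W-\Delta-E_x\in\cL_\Gamma^\perp .
\end{equation}

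We have $E_s=\wh S^{1/2}(V-I)\wh S^{1/2}$ and $E_x=\wh S^{-1/2}(V^{-1}-I)\wh S^{-1/2}$. Fact~\ref{fac:h} therefore gives $\ip{E_s}{E_x}=-h$. Moreover, $\|\wh S^{\pm1/2}M\wh S^{\pm1/2}-M\|\le(e^\delta-1)\|M\|$ in both the spectral and the Frobenius norm. By Part 1 of Fact~\ref{fac:h}, every $M\in\Sym$ satisfies
\begin{equation}\label{eq:compare}
|\ip{E_s-E_x}M-\ip{V-V^{-1}}M|\le0.003\,|M|_h,\qquad|\ip{E_s-E_x}M|\le2.01\,|M|_h .
\end{equation}

\begin{lemma}[Basic inequality]\label{lem:basic}
For all $Z,W\succeq0$ and $\Delta=\Delta(Z,W)$,
\[
\ip{E_s-E_x}\Delta\ \ge\ h+\|\Delta\|_F^2+0.9\tr[Z+W]-q(Z,W).
\]
\end{lemma}
\begin{proof}
The two matrices in \eqref{eq:membership} are orthogonal. Expanding their inner product and using $\ip{E_s}{E_x}=-h$, we get
\begin{align*}
\ip{E_s-E_x}\Delta&=h+\|\Delta\|_F^2+\ip{E_s}W+\ip{E_x}Z-\ip\Delta{W-Z}-\ip ZW\\
&=h+\|\Delta\|_F^2+\ip{E_s+2I}W+\ip{E_x+2I}Z-q(Z,W).
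\end{align*}
It remains to use $E_s+2I\succeq0.9I$ and $E_x+2I\succeq0.9I$.
\end{proof}

\subsection{Existence of small corrections}

\begin{lemma}\label{lem:exist}
There are $Z,W\succeq0$ with $q(Z,W)=0$, $\ \|\Delta(Z,W)\|_2\le2$ and $\tr[Z+W]\le5h$.
\end{lemma}
\begin{proof}
Let $\chi(x)=x^2/2$ for $x\le2$ and $\chi(x)=2x-2$ for $x\ge2$. This function is convex and continuously differentiable, with $\chi'(x)=\min\{x,2\}$. Consider the convex program
\[
\min\ \ip{E_x}M+\tr\chi(M)\quad\text{subject to}\quad M\in E_s+\cL_\Gamma,\quad M\succeq-2I .
\]
On the feasible set $\ip{E_x+\frac32I}{M+2I}\ge0$. Also $\chi(x)\ge2x-2$ for all $x$. So the objective is at least $\frac12\tr M$ minus a constant. Its feasible sublevel sets are therefore compact, and a minimizer $M$ exists.

The point $E_s$ is strictly feasible. So the KKT conditions give $W\succeq0$ with
\[
E_x+\chi'(M)-W\in\cL_\Gamma^\perp,\qquad\ip W{M+2I}=0 .
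\]
Put $\Delta=\chi'(M)$ and $Z=M-\Delta=(M-2I)_+$. Then \eqref{eq:membership} holds, so $\Delta=\Delta(Z,W)$. The eigenvalues of $\Delta$ lie in $[-2,2]$, and
\[
q(Z,W)=\ip Z{2I-\Delta}+\ip W{2I+M}=0+0 .
\]
Finally, let $x=\|\Delta\|_F$. Lemma~\ref{lem:basic} and \eqref{eq:compare} give
\[
h+x^2+0.9\tr[Z+W]\le2.01(2h+\sqrt h\,x)\le4.02h+1.02h+x^2 .
\]
Hence $\tr[Z+W]\le5h$.
\end{proof}

\subsection{\texorpdfstring{$S$}{S} move}

\begin{lemma}[$S$ move]\label{lem:move}
Suppose $h\le\rho$ and $\rho\ge0.01$. Let $\wt\Delta$ be a good direction, and let
\[
S^{\mathrm{new}}=\Gamma^{-1}\wh S^{1/2}\exp(\wt\Delta/20)\,\wh S^{1/2}\Gamma^{-\top}.
\]
Then $h(S^{\mathrm{new}},S_\eta)\le0.98\rho$ and $d(S,S^{\mathrm{new}})\le\sqrt\rho$.
\end{lemma}
\begin{proof}
Let $(Z,W)\in\cK_{5\rho}$ witness that $\wt\Delta$ is good. Write $\Delta=\Delta(Z,W)$, $x=\|\Delta\|_F$ and $\theta=1/20$. Since $\ip ZW\ge0$, the definition of $q$ gives $q\ge-5\rho(\|\Delta\|_2-2)_+$. So $\Psi\le\rho/10$ implies
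\[
\|\Delta\|_2\le3\qquad\text{and}\qquad q\le\rho/10 .
\]

We first bound the length of the step. By Lemma~\ref{lem:basic} and \eqref{eq:compare}, $h+x^2-\rho/10\le2.01(3h+\sqrt h\,x)$. Hence $x^2\le5.13\rho+2.01\sqrt\rho\,x$, and so $x\le4\sqrt\rho$. Thus $d(S,S^{\mathrm{new}})=\theta\|\wt\Delta\|_F\le\sqrt\rho$.

Next we bound the new divergence. Lemma~\ref{lem:basic} and the first inequality of \eqref{eq:compare} give
\[
\ip{V-V^{-1}}\Delta\ge h+x^2-\rho/10-0.003(3h+\sqrt h\,x)\ge0.98(h+x^2)-\rho/10 .
\]
Therefore
\begin{align*}
h(e^{\theta\Delta},V)&=\ip V{e^{-\theta\Delta}}+\ip{V^{-1}}{e^{\theta\Delta}}-2n\\
&\le h-\theta\ip{V-V^{-1}}\Delta+\theta^2\ip{V+V^{-1}}{\Delta^2}\\
&\le h-0.049(h+x^2)+0.005\rho+0.0025(9h+2x^2)\\
&\le0.9785\rho .
\end{align*}
The second line uses $e^z\le1+z+z^2$ for $|z|\le1$. The third uses Part 3 of Fact~\ref{fac:h}, and the last uses $h\le\rho$.

By congruence invariance, $h(S^{\mathrm{new}},S_\eta)=h(e^{\theta\wt\Delta},V)$. We have
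\[
\|e^{\pm\theta\wt\Delta}-e^{\pm\theta\Delta}\|_2\le e^{4\theta}\,\theta\,\|\wt\Delta-\Delta\|_2\le10^{-6}/n,\qquad\tr[V+V^{-1}]=2n+h .
\]
So replacing $\Delta$ by $\wt\Delta$ changes the divergence by at most $10^{-6}(2+\rho)\le0.001\rho$.
\end{proof}

\subsection{\texorpdfstring{$\eta$}{eta} move}

\begin{lemma}[$\eta$ move]\label{lem:eta}
The central path has the following properties.
\begin{enumerate}
\item $h(I,S_1)\le0.01$.
\item $h(S_\eta,S_{(1+\tau)\eta})\le n\tau^2$ for all $\eta,\tau>0$.
\item If $h(S,S_\eta)\le0.01$ and $\eta'=(1+\sqrt{D/n})\eta$, then $h(S,S_{\eta'})\le2D$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Part 1.} Let $h=h(I,S_1)$. By \eqref{eq:path}, $\ip{S_1-\Sf}{S_1^{-1}-I}=0$. Fact~\ref{fac:h} gives
\[
h=-\ip{S_1-I}{S_1^{-1}-I}=-\ip{\Sf-I}{S_1^{-1}-I}\le(h+\sqrt h)/20 ,
\]
so $\sqrt h\le1/19$.

\textbf{Part 2.} Let $\eta'=(1+\tau)\eta$, $V=S_\eta^{-1/2}S_{\eta'}S_\eta^{-1/2}$ and $h=h(I,V)$. By \eqref{eq:path},
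\[
0=\ip{S_{\eta'}-S_\eta}{S_{\eta'}^{-1}-(1+\tau)S_\eta^{-1}}=\ip{V-I}{V^{-1}-I}+\tau\tr[I-V].
\]
By Part 2 of Fact~\ref{fac:h}, $h=\tau\tr[I-V]\le\tau\sqrt{nh}$.

\textbf{Part 3.} Keep $V$ as in Part 2, and let $U=S_\eta^{-1/2}SS_\eta^{-1/2}$. Expanding the definition of $h$ gives
\[
h(U,V)=h(I,U)+h(I,V)+\ip{U^{-1}-I}{V-I}+\ip{U-I}{V^{-1}-I}.
\]
Here $h(I,U)\le0.01$ and $h(I,V)\le D$. By Part 1 of Fact~\ref{fac:h}, each inner product is at most $0.11(D+\sqrt D)\le0.22D$. The sum is at most $2D$.
\end{proof}

\appendix

\section{Initialization}\label{app:init}

We use the transformation of \cite[Lemma A.1]{hjstz22}, which follows \cite{cls19,jklps20}. We include its short proof because our final matrix is computed only approximately. In this section $n$, $m$, $A_i$, $b$ and $C$ refer to the original instance.

Let $\epsilon_0=\min\{\epsilon/2,\,1/(20n)\}$. Let $\wh C=C/\|C\|_2$, or $\wh C=0$ if $C=0$. Define
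\begin{gather*}
\overline A_i=\diag(A_i,\,0,\,b_i/R-\tr A_i),\qquad\overline b_i=b_i/R\qquad(i\in[m]),\\
\overline A_{m+1}=\diag(I_n,1,0),\qquad\overline b_{m+1}=n+1,\qquad\overline C=\diag(\epsilon_0\wh C,\,0,\,-1).
\end{gather*}
The $\overline A_i$ are linearly independent, and $I_{n+2}$ is primal feasible. The dual slack $\Sf=\overline A_{m+1}-\overline C$ satisfies $\|\Sf-I\|_F\le\epsilon_0\sqrt n\le1/20$.

\begin{lemma}\label{lem:init}
Let $X^\circ$ be feasible for the transformed instance, with value within $\epsilon_0^2$ of the optimum. Suppose $(1-\xi)X^\circ\preceq X'\preceq(1+\xi)X^\circ$, where $\xi=\epsilon_0/(n+1)$. Let $X'_{11}$ be the leading $n\times n$ block of $X'$. Then $X=RX'_{11}$ is PSD and satisfies \eqref{eq:accuracy}.
\end{lemma}
\begin{proof}
Let $\vartheta\ge0$ be the last diagonal entry of $X^\circ$. The matrix $\diag(X^*/R,\ n+1-\tr[X^*]/R,\ 0)$ is feasible, so
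\[
\epsilon_0\ip{\wh C}{X^\circ_{11}}-\vartheta\ge\epsilon_0\ip{\wh C}{X^*}/R-\epsilon_0^2 .
\]
This gives $\ip C{RX^\circ_{11}}\ge\ip C{X^*}-\epsilon_0\|C\|_2R$. Since $\tr X^\circ_{11}\le n+1$ and $\tr X^*\le nR$, it also gives $\vartheta\le4n\epsilon_0$. The $i$-th constraint then yields
\[
|\ip{A_i}{RX^\circ_{11}}-b_i|=\vartheta\,|R\tr A_i-b_i|\le4n\epsilon_0\big(R\|A_i\|_1+|b_i|\big).
\]
Finally, $\|X-RX^\circ_{11}\|_1\le R\xi\tr X^\circ_{11}\le\epsilon_0R$. Passing to $X$ therefore changes the objective by at most $\epsilon_0R\|C\|_2$, and the $i$-th constraint by at most $\epsilon_0R\|A_i\|_1$. Since $\epsilon_0\le\epsilon/2$, the bounds \eqref{eq:accuracy} follow.
\end{proof}

\section{From the Last Iterate to a Primal Solution}

We return to the notation of the transformed instance and of Section~\ref{sec:framework}.

\begin{lemma}\label{lem:primal}
Let $h(S,S_\eta)\le0.01$ and $2n/\epsilon_0^2\le\eta\le\poly$. Suppose we are given a scaling $\Gamma$ for $S$ satisfying \eqref{eq:kappa}, the matrix $\A_\Gamma$, and a preconditioner. Then a matrix $X'$ as in Lemma~\ref{lem:init} can be computed in time $O^*(mn^2+n^\omega)$.
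\end{lemma}
\begin{proof}
Let $\wh X=\wh S^{-1}+PE_x$ and $X^\circ=\Gamma^\top\wh X\Gamma/\eta$. By Fact~\ref{fac:h}, both $\|E_s\|_F$ and $\|E_x\|_F$ are at most $0.11e^\delta$. So the eigenvalues of $\wh X$ and of $\wh S_\eta$ lie in $[0.8,1.2]$.

Since $\wh X-\wh S_\eta^{-1}=-QE_x\in\cL_\Gamma^\perp$, we have $X^\circ\in S_\eta^{-1}/\eta+\cL^\perp=I+\cL^\perp$. Thus $X^\circ$ is primal feasible. Its duality gap against the feasible slack $S_\eta$ is
\[
\ip{X^\circ}{S_\eta}=\ip{\wh X}{\wh S_\eta}/\eta\le2n/\eta\le\epsilon_0^2 .
\]
By \eqref{eq:known} and Part 1 of Lemma~\ref{lem:proj}, we can compute a symmetric $\wh X'$ with $\|\wh X'-\wh X\|_F\le0.8\xi$, where $\xi$ is as in Lemma~\ref{lem:init}. Then $X'=\Gamma^\top\wh X'\Gamma/\eta$ satisfies $(1-\xi)X^\circ\preceq X'\preceq(1+\xi)X^\circ$.
\end{proof}

\begin{thebibliography}{HJSTZ22}
\small

\bibitem[ABZ26]{abz26} A. Amanov, M. van den Berg, and J. Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

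\bibitem[AC09]{ac09} N. Ailon and B. Chazelle. The fast Johnson--Lindenstrauss transform and approximate nearest neighbors. \emph{SIAM J. Comput.}, 2009.

\bibitem[AKPS19]{akps19} D. Adil, R. Kyng, R. Peng, and S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. In \emph{SODA}, 2019.

\bibitem[ARV09]{arv09} S. Arora, S. Rao, and U. Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 2009.

\bibitem[BCL94]{bcl94} K. Ball, E. Carlen, and E. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. \emph{Invent. Math.}, 1994.

\bibitem[Bha07]{b07} R. Bhatia. \emph{Positive Definite Matrices}. Princeton University Press, 2007.

\bibitem[CLS19]{cls19} M. B. Cohen, Y. T. Lee, and Z. Song. Solving linear programs in the current matrix multiplication time. In \emph{STOC}, 2019.

\bibitem[FR13]{fr13} S. Foucart and H. Rauhut. \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.

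\bibitem[Gro11]{g11} D. Gross. Recovering low-rank matrices from few coefficients in any basis. \emph{IEEE Trans. Inform. Theory}, 2011.

\bibitem[GW95]{gw95} M. Goemans and D. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM}, 1995.

\bibitem[HJSTZ22]{hjstz22} B. Huang, S. Jiang, Z. Song, R. Tao, and R. Zhang. Solving SDP faster: A robust IPM framework and efficient implementation. In \emph{FOCS}, 2022.

\bibitem[JKLPS20]{jklps20} H. Jiang, T. Kathuria, Y. T. Lee, S. Padmanabhan, and Z. Song. A faster interior point method for semidefinite programming. In \emph{FOCS}, 2020. arXiv:2009.10217.

\bibitem[JLSW20]{jlsw20} H. Jiang, Y. T. Lee, Z. Song, and S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. In \emph{STOC}, 2020.

\bibitem[JNT11]{jnt11} A. Juditsky, A. Nemirovski, and C. Tauvel. Solving variational inequalities with stochastic mirror-prox algorithm. \emph{Stochastic Systems}, 2011. arXiv:0809.0815.

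\bibitem[KW11]{kw11} F. Krahmer and R. Ward. New and improved Johnson--Lindenstrauss embeddings via the restricted isometry property. \emph{SIAM J. Math. Anal.}, 2011.

\bibitem[LR83]{lr83} G. Lotti and F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 1983.

\bibitem[LS15]{ls15} Y. T. Lee and A. Sidford. Efficient inverse maintenance and faster algorithms for linear programming. In \emph{FOCS}, 2015.

\bibitem[LSW15]{lsw15} Y. T. Lee, A. Sidford, and S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.

\bibitem[LSZ19]{lsz19} Y. T. Lee, Z. Song, and Q. Zhang. Solving empirical risk minimization in the current matrix multiplication time. In \emph{COLT}, 2019. arXiv:1905.04447.

\bibitem[LV21]{lv21} Y. T. Lee and S. Vempala. Tutorial on the robust interior point method. arXiv:2108.04734, 2021.

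\bibitem[NN94]{nn94} Y. Nesterov and A. Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem[Ope26]{o26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

\bibitem[Per20]{p20} F. Permenter. A geodesic interior-point method for linear optimization over symmetric cones. arXiv:2008.08047, 2020.

\bibitem[Pis75]{p75} G. Pisier. Martingales with values in uniformly convex spaces. \emph{Israel J. Math.}, 1975.

\bibitem[PW16]{pw16} M. Pilanci and M. Wainwright. Iterative Hessian sketch: Fast and accurate solution approximation for constrained least-squares. \emph{J. Mach. Learn. Res.}, 2016.

\bibitem[RFP10]{rfp10} B. Recht, M. Fazel, and P. Parrilo. Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization. \emph{SIAM Review}, 2010.

\bibitem[SZ26]{sz26} Z. Song and R. Zhang. A matrix Lee--Sidford barrier and faster semidefinite programming. arXiv:2611.30757, 2026.

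\bibitem[Uzn26]{u26} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\end{thebibliography}
\end{document}
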